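\documentclass[reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sph}{\mathbb S}
\newcommand{\SN}{\mathbb S^N}
\newcommand{\R}{\mathbb R}
\newcommand{\intS}{\int_{\SN}}
\newcommand{\Bc}{\overline B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}

\title[Axial symmetry of Onsager vortices on $\SN$]{Lin's conjecture and axial symmetry for a $Q$-curvature-type problem on $\SN$ in every dimension $N\geq2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

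\begin{abstract}
Let $N\geq2$, $\alpha\geq\frac12$ and $\gamma\neq0$. We show that all solutions of
$$\alpha P_Nu+(N-1)!\left(1-\frac{e^{Nu+\gamma\xi_{N+1}}}{\intS e^{Nu+\gamma\xi_{N+1}}\,dw}\right)=0\qquad\text{on }\SN$$
are axially symmetric. For $N=2$ this settles the conjecture of C.-S. Lin on spherical Onsager vortices. The proof extends a solution to a convex function on the unit ball and shows that its horizontal derivatives cannot change sign.
\end{abstract}
\maketitle

\section{Introduction and main results}

Equip the unit sphere $\SN\subset\R^{N+1}$ with its rotation-invariant probability measure $dw$. Given $\alpha>0$ and $\gamma\in\R$, we study the $Q$-curvature-type equation with a linear external field
\begin{equation}\label{eq:main}
\alpha P_Nu+(N-1)!\left(1-\frac{e^{Nu+\gamma\xi_{N+1}}}{\intS e^{Nu+\gamma\xi_{N+1}}\,dw}\right)=0\qquad\text{on }\SN.
\end{equation}
Here $P_N$ is the conformally covariant operator of order $N$. It annihilates constants and multiplies spherical harmonics of degree $k\geq1$ by $\Gamma(k+N)/\Gamma(k)$. Thus $P_2=-\Delta$, $P_4$ is the Paneitz operator, and $P_N$ is nonlocal for odd $N$. Weak solutions in $H^{N/2}(\SN)$ are smooth, by Beckner's inequality \cite{Beckner} and elliptic regularity, so we consider only smooth solutions.

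The field arises as a Lagrange multiplier. The normalized density in \eqref{eq:main} is a critical point of the free energy
\begin{equation}\label{eq:free}
\mathcal F_\alpha(g)=\frac{2\alpha}{N}\intS g\log g\,dw+\iint_{\SN\times\SN}\log(1-\xi\cdot\eta)\,g(\xi)g(\eta)\,dw(\xi)\,dw(\eta)
\end{equation}
among probability densities with a prescribed center of mass. When the center of mass is the origin, the multiplier vanishes, and one obtains the equation behind the Chang--Yang conjecture \cite{CY87,CY95}.

\medskip

On $\Sph^2$, put $\rho=8\pi/\alpha$, $v=2u/\rho$ and $\mathbf n=-e_3$. Then \eqref{eq:main} becomes the equation of the spherical Onsager vortex,
\begin{equation}\label{eq:onsager}
\Delta v+\frac{e^{\rho v-\gamma\,\mathbf n\cdot\xi}}{\int_{\Sph^2}e^{\rho v-\gamma\,\mathbf n\cdot\xi}\,dA}-\frac1{4\pi}=0,
\end{equation}
where $dA=4\pi\,dw$. See \cite{CK,Lin1} for the background in statistical mechanics. Lin \cite{Lin1} proved that for $\rho<8\pi$ the solution is unique and axially symmetric. He made the following conjecture, which is Conjecture C in \cite{GM}.

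\medskip
\noindent\textbf{Conjecture} (Lin). \emph{For $\gamma>0$ and $0<\rho\leq16\pi$, every solution of \eqref{eq:onsager} is axially symmetric about $\mathbf n$.}
\medskip

For each $\gamma>0$, Lin \cite{Lin2} verified this when $\rho$ is slightly larger than $8\pi$. Gui and Moradifam \cite{GM} proved it for $\gamma\leq\frac{\rho}{8\pi}-1$ by the sphere covering inequality. Bartolucci, Gui, Jevnikar and Moradifam \cite{BGJM} obtained a symmetry result in a larger, but still bounded, range of $\gamma$. The sphere covering inequality needs an upper bound on the curvature of the metric defined by the density. That bound fails on a polar cap as soon as $\gamma>\frac\rho{8\pi}-1$.

Without a field, solutions are known to be constant for $\alpha\geq\frac12$, $\alpha\neq1$. For $N=2$ this was completed in \cite{GM}. For $N\geq3$, Gui, Li, Wei and Ye \cite{GLWY} treated stable constrained critical points, and Gui, Hu, Li, Wei, Xie and Ye \cite{GHLWXY} treated all solutions. The argument of \cite{GHLWXY} compares a spectral gap with an upper bound for the density, and it uses the vanishing of the center of mass, which fails when $\gamma\neq0$. We know of no earlier symmetry result for $N\geq3$, $\alpha<1$ and general $\gamma$.

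We prove symmetry for every field strength and in every dimension.

\begin{theorem}\label{thm:main}
Let $N\geq2$, $\alpha\geq\frac12$ and $\gamma\in\R$, with $(\alpha,\gamma)\neq(1,0)$. Then every solution of \eqref{eq:main} is a function of $\xi_{N+1}$ alone. In particular, Lin's conjecture is true.
\end{theorem}

\begin{remark}
When $\gamma=0$ the axis is arbitrary, so the theorem says that $u$ is constant. It therefore contains the rigidity theorems of \cite{GM} and \cite{GHLWXY}, neither of which is used in the proof. The pair $(1,0)$ is excluded because of the solutions $-\log(1-a\cdot\xi)$, $|a|<1$.
\end{remark}

\begin{remark}
The constant $\frac12$ cannot be lowered. For $\gamma=0$ and $\alpha$ slightly below $\frac12$ there are nonconstant solutions, and these can be rotated off the axis; see \cite{Lin2} for $N=2$ and \cite{GHX} for $N=4$. We make no claim about the number of axially symmetric solutions.
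\end{remark}

\begin{corollary}\label{cor:free}
Let $N\geq2$, $\alpha\geq\frac12$ and $0<|a|<1$. Every smooth positive critical point of $\mathcal F_\alpha$ among probability densities with center of mass $a$ is axially symmetric about $a$.
\end{corollary}

Theorem \ref{thm:main} comes from a statement about convex fields. Let $B$ be the open unit ball of $\R^{N+1}$, and for $\Psi\in C^\infty(\Bc)$ consider
\begin{equation}\label{eq:general}
\alpha P_Nu+(N-1)!\left(1-\frac{e^{Nu+\Psi}}{\intS e^{Nu+\Psi}\,dw}\right)=0\qquad\text{on }\SN.
\end{equation}

\begin{theorem}\label{thm:convex}
Let $N\geq2$ and $\alpha\geq\frac12$, and let $\Psi\in C^\infty(\Bc)$ be convex. If $N\geq3$, assume also that $\nabla\Psi(0)=0$. Then every solution of \eqref{eq:general} extends to a convex $C^1$ function on $\Bc$ which is monotone in every direction $e$ such that $\partial_e\Psi\equiv0$.

Consequently, if $\Psi$ depends only on $\xi_1,\dots,\xi_k$, where $0\leq k\leq N$, then after a rotation of the other coordinates $u$ depends only on $\xi_1,\dots,\xi_{k+1}$.
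\end{theorem}

Like \cite{GHLWXY,GLWY}, we start from the logarithmic Green representation. We use it to extend the equation to $B$, where the solution becomes convex. Translations in a direction $e$ with $\partial_e\Psi\equiv0$ are then symmetries of the extended equation, although they do not preserve the sphere. So the derivative in the direction $e$ solves a linear integral equation with a positive kernel. If it changes sign, its positive and negative parts generate two potentials. An identity of Kazdan--Warner type bounds the overlap of these potentials from above, while the geometry of the ball bounds it from below. The two bounds are compatible only if $\alpha<\frac12$.

Section \ref{sec:ext} constructs the extension and proves the identity. Section \ref{sec:est} contains the lower bounds, with separate arguments for $N\geq3$ and $N=2$. The main results are deduced in Section \ref{sec:proof}.

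\section{A convex extension and an integral identity}\label{sec:ext}

In this section and the next, $\Psi\in C^\infty(\Bc)$ is convex and $u$ solves \eqref{eq:general}. We set
\begin{equation*}
\beta=\frac N\alpha,\qquad U=Nu-\log\intS e^{Nu+\Psi}\,dw,\qquad g=e^{U+\Psi}.
\end{equation*}
Then $\intS g\,dw=1$, and $\alpha\geq\frac12$ means $\beta\leq2N$. On functions of mean zero, $(N-1)!\,P_N^{-1}$ has the kernel $-\log(1-\xi\cdot\eta)$; see \cite{Beckner,GLWY}. Hence \eqref{eq:general} is equivalent to
\begin{equation}\label{eq:green}
U(\xi)=c-\beta\intS\log(1-\xi\cdot\eta)\,g(\eta)\,dw(\eta),\qquad\xi\in\SN,
\end{equation}
for some constant $c$.

We write $d\zeta$ for Lebesgue measure on $B$ divided by the area of $\SN$, so that $\int_B\operatorname{div}X\,d\zeta=\intS X(\eta)\cdot\eta\,dw(\eta)$. For $|b|<1$ and $\xi=(x,z)\in\R^N\times\R$, let
\begin{equation}\label{eq:tau}
\tau(\xi)=\frac{(\sqrt{1-b^2}\,x,\ z-b)}{1-bz},\qquad\sigma(\xi)=\frac{\sqrt{1-b^2}}{1-bz}.
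\end{equation}
The map $\tau$ is a projective automorphism of $\Bc$, and
\begin{equation}\label{eq:mobius}
1-\tau(\xi)\cdot\tau(\eta)=\sigma(\xi)\sigma(\eta)(1-\xi\cdot\eta).
\end{equation}
Its restriction to $\SN$ is a M\"obius map with conformal factor $\sigma$. We also use these maps with other choices of the $z$-axis.

\subsection{Two integral operators}
For $\xi,\zeta\in\Bc$ define
\begin{equation*}
\delta(\xi,\zeta)=\sqrt{(1-\xi\cdot\zeta)^2-(1-|\xi|^2)(1-|\zeta|^2)},\qquad\cG f(\xi)=\int_B\frac{f(\zeta)}{\delta(\xi,\zeta)}\,d\zeta.
\end{equation*}
The kernel of $\cG$ is positive and symmetric. We identify functions on $\Bc$ with functions on $\Sph^{N+2}\subset\R^{N+1}\times\R^2$ that do not depend on the last two coordinates.

\begin{lemma}\label{lem:G}
Let $\xi\in B$, let $X\in\Sph^{N+2}$ lie over $\xi$, and let $f$ be bounded or nonnegative. Then
\begin{equation}\label{eq:G}
\cG f(\xi)=\intS\int_0^1f\bigl(s\xi+(1-s)\eta\bigr)(1-s)^{N-1}\,ds\,dw(\eta)=\frac1{N+1}\int_{\Sph^{N+2}}\frac{f(Y)}{1-X\cdot Y}\,dw(Y).
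\end{equation}
In particular, $\cG1=\frac1N$ and $\cG$ maps $L^\infty(B)$ into $C(\Bc)$. If $f\geq0$ is bounded, with mass $M=\int_Bf\,d\zeta>0$ and barycenter $a$, then
\begin{equation}\label{eq:Glower}
\cG f(\xi)>\int_B\frac{f(\zeta)}{1-\xi\cdot\zeta}\,d\zeta\geq\frac M{1-a\cdot\xi}.
\end{equation}
\end{lemma}

\begin{proof}
The map $(s,\eta)\mapsto\zeta=s\xi+(1-s)\eta$ is a diffeomorphism from $(0,1)\times\SN$ onto $B\setminus\{\xi\}$, with Jacobian $(1-s)^N(1-\xi\cdot\eta)$. Since $|\zeta-s\xi|=1-s$, the number $s$ is the smaller root of
$$(1-|\xi|^2)s^2-2(1-\xi\cdot\zeta)s+1-|\zeta|^2=0.$$
Therefore
\begin{equation}\label{eq:s}
\frac1s=\frac{1-\xi\cdot\zeta+\delta}{1-|\zeta|^2},\qquad(1-s)(1-\xi\cdot\eta)=1-\xi\cdot\zeta-s(1-|\xi|^2)=\delta.
\end{equation}
This gives the first formula in \eqref{eq:G}. The second holds because the measure $dw$ on $\Sph^{N+2}$ projects to $(N+1)\,d\zeta$, and the mean of $(A-C\cos\theta)^{-1}$ over a period is $(A^2-C^2)^{-1/2}$. It exhibits $\cG$ as convolution with an integrable kernel, which gives the continuity. Finally, \eqref{eq:Glower} follows from $\delta<1-\xi\cdot\zeta$ and Jensen's inequality.
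\end{proof}

For $f$ H\"older continuous on $\Bc$, set
\begin{equation}\label{eq:T}
\cT f(\xi)=-\intS\log(1-\xi\cdot\eta)f(\eta)\,dw(\eta)+\int_B\frac{\kappa(\xi,\zeta)}{\delta(\xi,\zeta)}f(\zeta)\,d\zeta,
\end{equation}
where
\begin{equation*}
\kappa=\frac{1-|\xi|^2}{1-\xi\cdot\zeta+\delta}=\frac{1-\xi\cdot\zeta-\delta}{1-|\zeta|^2}.
\end{equation*}
The second term in \eqref{eq:T} is monotone in $f$ and vanishes on $\SN$.

\begin{lemma}\label{lem:T}
The function $\cT f$ is continuous on $\Bc$. There is a constant $C_f$ such that, for $\xi\in B$,
\begin{equation}\label{eq:T2}
\cT f(\xi)=C_f+\intS\int_0^1\bigl[f\bigl(s\xi+(1-s)\eta\bigr)-f(\eta)\bigr]\frac{(1-s)^{N-1}}s\,ds\,dw(\eta).
\end{equation}
In particular, $\cT f$ is convex if $f$ is convex.
\end{lemma}

\begin{proof}
The first term in \eqref{eq:T} is continuous, since $1-\xi\cdot\eta\geq\frac12|\xi-\eta|^2$. In the variables $(s,\eta)$ we have
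$$0\leq\kappa\leq\min\left\{2,\ \frac{1-|\xi|^2}{(1-s)(1-\xi\cdot\eta)}\right\}.$$
By \eqref{eq:G} and dominated convergence, the second term is continuous in $B$ and tends to zero at $\SN$.

Fix $\xi\in B$ and restrict the integral in \eqref{eq:T2} to $|\zeta|^2<1-\varepsilon$. Since $1-|\zeta|^2=2s(1-\xi\cdot\eta)-s^2|\xi-\eta|^2$, this means $s>s_\varepsilon(\eta)$, where
$$s_\varepsilon(\eta)=\frac{\varepsilon\,(1+o(1))}{2(1-\xi\cdot\eta)}$$
uniformly in $\eta$ as $\varepsilon\to0$. Thus $\int_{s_\varepsilon}^1(1-s)^{N-1}s^{-1}ds=\log(1-\xi\cdot\eta)+C_\varepsilon+o(1)$, with $C_\varepsilon$ independent of $\xi$ and $\eta$. Also $s^{-1}=\kappa+2\delta/(1-|\zeta|^2)$ by \eqref{eq:s}. The restricted integral therefore equals
\begin{equation*}
\cT f(\xi)+\int_{|\zeta|^2<1-\varepsilon}\frac{2f(\zeta)}{1-|\zeta|^2}\,d\zeta-C_\varepsilon\intS f\,dw+o(1).
\end{equation*}
The two middle terms do not depend on $\xi$. Letting $\varepsilon\to0$ proves \eqref{eq:T2}.
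\end{proof}

\begin{remark}
Formula \eqref{eq:T2} is a renormalized Riesz potential \cite{Riesz} of order $N$ for the wave operator on $\R^{N+1,1}$, applied to a function homogeneous of degree $-N$. Its relation to $P_N$ is an instance of the ambient construction of \cite{GJMS}. We will not need this interpretation.
\end{remark}

\subsection{The extension}
Let $U_0$ be the right-hand side of \eqref{eq:green}, regarded as a function on $\Bc$, and define
\begin{equation*}
g_j=e^{U_j+\Psi},\qquad U_{j+1}=c+\beta\,\cT g_j,\qquad j\geq0.
\end{equation*}
For $n\in\R^{N+1}$ we write
\begin{equation*}
D_nf(\zeta)=Nf(\zeta)+(\zeta-n)\cdot\nabla f(\zeta).
\end{equation*}

\begin{proposition}\label{prop:ext}
The functions $U_j$ are convex, belong to $C^1(B)$, and equal $U$ on $\SN$. They increase uniformly to a convex function in $C^1(\Bc)$, again denoted by $U$. With $g=e^{U+\Psi}$ on $\Bc$, we have $U=c+\beta\,\cT g$ and
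\begin{align}
\nabla U&=\beta\,\cG\nabla g,\label{eq:grad}\\
\beta+(\xi-n)\cdot\nabla U(\xi)&=\beta\,\cG D_ng(\xi)\qquad\text{for all }n\in\R^{N+1}.\label{eq:Dn}
\end{align}
Both identities also hold with $(U_{j+1},g_j)$ in place of $(U,g)$. Moreover, $\nabla U_j\to\nabla U$ in $B$.
\end{proposition}

\begin{proof}
The function $U_0$ is convex, and
\begin{equation}\label{eq:U0}
|\nabla U_0(\zeta)|\leq C\intS\frac{dw(\eta)}{1-\zeta\cdot\eta}\leq C\log\frac2{1-|\zeta|^2}.
\end{equation}
So $g_0$ is convex and H\"older continuous. Differentiating \eqref{eq:T2} gives $\nabla U_1=\beta\,\cG\nabla g_0$. This is bounded by \eqref{eq:G} and \eqref{eq:U0}, because $1-|s\xi+(1-s)\eta|^2\geq s(1-s)|\xi-\eta|^2$. Let $\Lambda$ be the Lipschitz constant of $U_1$.

A continuous convex function which lies above $U_1$ and agrees with it on $\SN$ is $\Lambda$-Lipschitz. Indeed, along any chord its slope is at least $-\Lambda$ at the first endpoint and at most $\Lambda$ at the second. Now Lemma \ref{lem:T} and induction show that each $U_j$ with $j\geq1$ is convex, equals $U$ on $\SN$, and satisfies
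$$U_j=U_0+\beta\int_B\frac\kappa\delta\,g_{j-1}\,d\zeta\geq U_{j-1},$$
hence is $\Lambda$-Lipschitz. The sequence therefore converges uniformly to a convex Lipschitz function $U$, and $U=c+\beta\,\cT g$.

Differentiating \eqref{eq:T2} gives \eqref{eq:grad}, so $U\in C^1(\Bc)$ by Lemma \ref{lem:G}. With $\zeta=s\xi+(1-s)\eta$ we have
$$-\frac d{ds}\bigl[(1-s)^Ng(\zeta)\bigr]=(1-s)^{N-1}D_\xi g(\zeta).$$
Hence $(\cG D_\xi g)(\xi)=\intS g\,dw=1$. Together with \eqref{eq:grad}, this proves \eqref{eq:Dn}. The same computations apply to $(U_{j+1},g_j)$. The gradients converge because all the functions are convex and differentiable.
\end{proof}

For the first member of the sequence, direct differentiation gives
\begin{equation}\label{eq:base}
\beta+(\xi-n)\cdot\nabla U_0(\xi)=\beta\intS\frac{1-n\cdot\eta}{1-\xi\cdot\eta}\,g(\eta)\,dw(\eta).
\end{equation}

\subsection{The identity}
Fix a unit vector $e$ with $\partial_e\Psi\equiv0$, and put
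\begin{equation}\label{eq:nu}
\phi_\pm=\max\{\pm\partial_eU,0\},\qquad\nu_\pm=g\phi_\pm,\qquad M_\pm=\int_B\nu_\pm\,d\zeta,\qquad\Phi=\min\{\cG\nu_+,\cG\nu_-\}.
\end{equation}
We measure the overlap of the two potentials by the affine function
\begin{equation}\label{eq:p}
p(n)=\beta\int_B\Phi\,D_ng\,d\zeta,\qquad n\in\R^{N+1}.
\end{equation}

\begin{lemma}\label{lem:identity}
For either choice of sign and every $n\in\R^{N+1}$,
\begin{equation}\label{eq:identity}
p(n)=\int_B\bigl(\beta-N+(n-\zeta)\cdot\nabla\Psi(\zeta)\bigr)\,\nu_\pm(\zeta)\,d\zeta.
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_eg=\nu_+-\nu_-$, so \eqref{eq:grad} gives $\partial_eU=\beta(\cG\nu_+-\cG\nu_-)$. Hence $\beta\Phi=\beta\,\cG\nu_\pm-\phi_\pm$. By the symmetry of $\cG$ and \eqref{eq:Dn},
\begin{equation*}
p(n)=\int_B\nu_\pm\bigl(\beta+(\zeta-n)\cdot\nabla U\bigr)\,d\zeta-\int_B\phi_\pm D_ng\,d\zeta.
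\end{equation*}
Substituting $D_ng=g\,\bigl(N+(\zeta-n)\cdot\nabla(U+\Psi)\bigr)$ proves \eqref{eq:identity}.
\end{proof}

\section{Lower bounds for the overlap}\label{sec:est}

This section proves the following statement.

\begin{proposition}\label{prop:sign}
Let $\beta\leq2N$, and assume $\nabla\Psi(0)=0$ if $N\geq3$. If $\partial_e\Psi\equiv0$, then $\partial_eU$ does not change sign in $B$.
\end{proposition}

\subsection{The case $N\geq3$}
Here the lower bound is a property of all nonnegative convex functions.

\begin{lemma}\label{lem:slice}
Let $N\geq3$, let $a,a'\in B$, and put $L(\zeta)=\max\{1-a\cdot\zeta,\,1-a'\cdot\zeta\}$. Every nonnegative convex Lipschitz function $f$ on $\Bc$ satisfies
\begin{equation*}
\int_B\frac{D_0f}{L}\,d\zeta\geq\frac12\intS f\,dw.
\end{equation*}
\end{lemma}

\begin{proof}
We have $D_0f=\operatorname{div}(\zeta f)-f$ and $\zeta\cdot\nabla L=L-1$ almost everywhere. The divergence theorem gives
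\begin{equation}\label{eq:slice1}
\int_B\frac{D_0f}L\,d\zeta=\intS\frac fL\,dw-\int_B\frac f{L^2}\,d\zeta.
\end{equation}
Write $\zeta=(\zeta',\zeta'')$, where $\zeta'$ lies in a two-dimensional subspace containing $a$ and $a'$, and $\zeta''\in\R^{N-1}$. Then $L$ depends only on $\zeta'$. By convexity, the values of $\zeta''\cdot\nabla_{\zeta''}f$ at $(\zeta',\zeta'')$ and $(\zeta',-\zeta'')$ have a nonnegative sum. Therefore
\begin{equation*}
\intS\frac{|\zeta''|^2f}{L^2}\,dw=\int_B\frac{(N-1)f+\zeta''\cdot\nabla_{\zeta''}f}{L^2}\,d\zeta\geq2\int_B\frac f{L^2}\,d\zeta.
\end{equation*}
Since $|L-1|\leq|\zeta'|$, on $\SN$ we have $|\zeta''|^2=1-|\zeta'|^2\leq L(2-L)$. Thus $\int_BfL^{-2}\,d\zeta\leq\intS(L^{-1}-\frac12)f\,dw$, and the lemma follows from \eqref{eq:slice1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sign} for $N\geq3$]
The assumptions on $\Psi$ give $\zeta\cdot\nabla\Psi\geq0$. Every $g_j$ is convex and Lipschitz; for $j=0$ this is because the integral in \eqref{eq:U0} is bounded when $N\geq3$. We claim that
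\begin{equation}\label{eq:half}
\beta+\xi\cdot\nabla U_j(\xi)\geq\frac\beta2\qquad\text{in }B.
\end{equation}
For $j=0$ this follows from \eqref{eq:base}. If it holds for $j$, then $D_0g_j\geq(N-\frac\beta2)g_j\geq0$. So \eqref{eq:Dn}, \eqref{eq:Glower} and Lemma \ref{lem:slice} with $a=a'=\xi$ yield
\begin{equation*}
\beta+\xi\cdot\nabla U_{j+1}(\xi)=\beta\,\cG D_0g_j(\xi)\geq\beta\int_B\frac{D_0g_j(\zeta)}{1-\xi\cdot\zeta}\,d\zeta\geq\frac\beta2.
\end{equation*}
This proves \eqref{eq:half}. In the limit we obtain $D_0g\geq0$. Note also that $D_0g(0)>0$.

Suppose that $\partial_eU$ changes sign, so that $M=\min\{M_+,M_-\}>0$. Let $L$ be defined as in Lemma \ref{lem:slice} by the barycenters of $\nu_+$ and $\nu_-$. By \eqref{eq:Glower}, $\Phi>M/L$ in $B$. Lemmas \ref{lem:slice} and \ref{lem:identity} now give
\begin{equation*}
\frac\beta2M\leq\beta M\int_B\frac{D_0g}L\,d\zeta<p(0)\leq(\beta-N)M.
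\end{equation*}
Hence $\beta>2N$, a contradiction.
\end{proof}

\subsection{A concavity property for $N=2$}
For the rest of this section $N=2$ and $0<\beta\leq4$. In place of Lemma \ref{lem:slice} we use a property stronger than the convexity of $U$.

\begin{proposition}\label{prop:concave}
The function $G=e^{-U/4}$ is concave on $\Bc$.
\end{proposition}

The proof uses the envelope method of Alvarez, Lasry and Lions \cite{ALL}. Let $A(\xi)=I-\xi\otimes\xi$, and define
\begin{equation*}
\cL f=\tr(A\,\nabla^2f)-2\xi\cdot\nabla f\quad\text{in }B,\qquad\cL f=\Delta_{\Sph^2}(f|_{\Sph^2})\quad\text{on }\Sph^2.
\end{equation*}
In $B$, the operator $(1-|\xi|^2)\cL$ is the Laplacian of hyperbolic three-space in the Klein model. The volume element is $4\pi(1-|\zeta|^2)^{-2}d\zeta$, the distance $d$ satisfies $\coth d=(1-\xi\cdot\zeta)/\delta$, and the Green function is $(\coth d-1)/4\pi$. So the second term in \eqref{eq:T} is the Green potential of $(1-|\zeta|^2)f$. Moreover, $\cL\log(1-\xi\cdot\eta)=-1$ in $B$ when $|\eta|=1$. It follows that $U_j,U\in C^2(B)$ and
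\begin{equation}\label{eq:pde}
\cL U_0=\beta\quad\text{and}\quad\cL U_{j+1}=\beta(1-g_j)\quad\text{in }B,\qquad\cL U=\beta(1-e^{U+\Psi})\quad\text{on }\Bc.
\end{equation}
On $\Sph^2$ the last equation is \eqref{eq:general} itself.

The maps \eqref{eq:tau} are hyperbolic isometries of $B$ and conformal maps of $\Sph^2$. Both in $B$ and on $\Sph^2$ we have
$$\cL(f\circ\tau)=\sigma^2(\cL f)\circ\tau,\qquad\cL\log\sigma=1-\sigma^2.$$
Hence the substitution
\begin{equation}\label{eq:subst}
f\longmapsto f\circ\tau+4\log\sigma
\end{equation}
turns the equation $\cL f=\beta(1-e^{f+\Psi})$ into $\cL f=F(\xi,f)$, and likewise for the corresponding inequalities, where
\begin{equation*}
F(\xi,r)=4-(4-\beta)\sigma^2-\beta\bigl(\sigma^{-1}e^{(\Psi\circ\tau)/2}\bigr)^2e^r.
\end{equation*}
On $k=e^{-f/4}$ the substitution acts by $k\mapsto\sigma^{-1}k\circ\tau$. This operation preserves affine functions and order, so it preserves convexity, concavity and concave envelopes. In particular $\sigma^{-1}e^{(\Psi\circ\tau)/2}$ is convex. Since $\sigma^2$ is convex and $\beta\leq4$, the function $F(\cdot,r)$ is concave for every $r$.

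Let $G^*$ be the least concave majorant of $G$ on $\Bc$, and let $U^*=-4\log G^*$.

\begin{lemma}\label{lem:envelope}
Let $h\in C^2(B)$ satisfy $h\leq U^*$, with equality at $\xi\in B$. Then $\cL h\leq\beta(1-e^{U^*+\Psi})$ at $\xi$.
\end{lemma}

\begin{proof}
The function $e^{-h/4}$ touches the concave function $G^*$ from above at $\xi$. So its affine tangent at $\xi$ lies above $G^*$, and is positive on $\Bc$. For a suitable axis and $b$, the substitution \eqref{eq:subst} makes this affine function constant. We apply it to $U$, $U^*$ and $h$, and keep the same notation. Then $\cL U=F(\cdot,U)$ on $\Bc$, the function $U^*$ is convex, and
$$\nabla h(\xi)=0,\qquad U\geq U^*\geq r:=h(\xi).$$
We must show that $\cL h(\xi)\leq F(\xi,r)$.

By Carath\'eodory's theorem, $\xi=\sum_i\lambda_i\xi_i$ is a finite convex combination, with all $\lambda_i>0$, of points $\xi_i\in\Bc$ at which $U(\xi_i)=r$. Since $U^*$ is convex and $h\leq U^*\leq U$,
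\begin{equation}\label{eq:contact}
h\Bigl(\sum_i\lambda_i\zeta_i\Bigr)\leq\sum_i\lambda_iU(\zeta_i)
\end{equation}
for $\zeta_i\in\Bc$ near $\xi_i$, with equality when $\zeta_i=\xi_i$. Let $H_i$ be the Euclidean Hessian of $U$ at $\xi_i$ if $\xi_i\in B$, and the spherical Hessian of $U|_{\Sph^2}$ if $\xi_i\in\Sph^2$. In the second case $A(\xi_i)$ is the projection onto the tangent plane. As $\xi_i$ is a minimum point, in both cases $H_i\geq0$ and $\tr(A(\xi_i)H_i)=F(\xi_i,r)$.

Let $T$ be the span of the vectors $\xi_i-\xi$. We have $U^*=r$ near $\xi$ in $\xi+T$, so $H:=\nabla^2h(\xi)$ is nonpositive on $T$. For $\omega\in T^\perp$ we have $\omega\cdot\xi_i=\omega\cdot\xi$. Consequently the quadratic forms $A(\xi_i)$ and $A(\xi)$ agree on $T^\perp$, and
$$\sum_i\lambda_iA(\xi_i)\omega=A(\xi)\omega\qquad\text{for }\omega\in T^\perp.$$
Choose a basis $(\omega_k)$ of $T^\perp$ that is orthonormal for this positive definite form, and put $v_k=A(\xi)\omega_k$ and $v_{ik}=A(\xi_i)\omega_k$. By Bessel's inequality, the matrices
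$$A(\xi)-\sum_kv_k\otimes v_k\qquad\text{and}\qquad A(\xi_i)-\sum_kv_{ik}\otimes v_{ik}$$
are nonnegative. They vanish on $T^\perp$, so their ranges lie in $T$.

Move each $\zeta_i$ away from $\xi_i$ with velocity $v_{ik}$, along a line if $\xi_i\in B$ and along a great circle otherwise. Since $\nabla h(\xi)=0$, the second-order terms of \eqref{eq:contact} give $H(v_k,v_k)\leq\sum_i\lambda_iH_i(v_{ik},v_{ik})$. Altogether,
\begin{equation*}
\cL h(\xi)=\tr(A(\xi)H)\leq\sum_kH(v_k,v_k)\leq\sum_{i,k}\lambda_iH_i(v_{ik},v_{ik})\leq\sum_i\lambda_iF(\xi_i,r)\leq F(\xi,r).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:concave}]
Up to a constant factor, $e^{-U_0/4}$ is a geometric mean of nonnegative affine functions, raised to the power $\beta/4\leq1$. It is therefore concave, and it lies above $G$. Thus $U_0\leq U^*\leq U$. In particular, $U^*$ is continuous on $\Bc$ and equals $U$ on $\Sph^2$.

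Suppose that $U_j\leq U^*$, but $U_{j+1}>U^*$ somewhere. For small $\varepsilon>0$, the function $U_{j+1}+\varepsilon U_0-U^*$ then attains its maximum at an interior point. At this point Lemma \ref{lem:envelope} and \eqref{eq:pde} give
$$\beta(1-g_j)+\varepsilon\beta\leq\beta(1-e^{U^*+\Psi})\leq\beta(1-g_j),$$
which is absurd. By induction $U_j\leq U^*$ for all $j$. Hence $U=U^*$, that is, $G=G^*$.
\end{proof}

\subsection{The case $N=2$}
We shall use the following overlap inequality on $\Sph^4$:
\begin{equation}\label{eq:caps}
\int_{\Sph^4}\min\left\{\frac1{1-X\cdot Y},\frac1{1-X\cdot Z}\right\}dw(X)>\frac34\qquad\text{for }Y,Z\in\Sph^4,\ Z\neq-Y.
\end{equation}
To see this, note that at each level the superlevel sets of the two functions are caps of the same measure $m$. Their intersection has measure at least $\max\{2m-1,0\}$. Equality holds for all $m$ if $Z=-Y$, and otherwise it fails for $m$ near $\frac12$. For $Z=-Y$ the integral equals $\frac32\int_0^1\frac{1-t^2}{1+t}\,dt=\frac34$.

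\begin{proof}[Proof of Proposition \ref{prop:sign} for $N=2$]
Suppose that $M_+$ and $M_-$ are both positive, and let $a_\pm$ be the barycenters of $\nu_\pm$.

\emph{Step 1: an upper bound.} By \eqref{eq:G}, $\cG$ is the Green operator of the conformal Laplacian $-\Delta+2$ of $\Sph^4$. The function $\Phi$ is the minimum of two supersolutions of this operator, so it is a supersolution. Thus $\mu=\frac13(-\Delta+2)\Phi\,dw$, taken in the sense of distributions, is a nonnegative measure on $\Sph^4$, and
\begin{equation}\label{eq:mu}
\int_B\Phi f\,d\zeta=\int\cG f\,d\mu\qquad\text{for }f\in C(\Bc).
\end{equation}
Since $\cG1=\frac12$, its total mass satisfies $0<|\mu|=2\int_B\Phi\,d\zeta\leq2\int_B\cG\nu_\pm\,d\zeta=M_\pm$.

Consider the affine function $q=p+(4-\beta)|\mu|$. By \eqref{eq:mu}, \eqref{eq:Dn} and Proposition \ref{prop:concave}, for $n\in\Bc$,
\begin{equation*}
q(n)=\int\bigl(4+(\xi-n)\cdot\nabla U\bigr)\,d\mu=4\int\frac{G(\xi)+(n-\xi)\cdot\nabla G(\xi)}{G(\xi)}\,d\mu\geq4G(n)\int\frac{d\mu}G.
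\end{equation*}
So $q>0$ on $\Bc$. Taking reciprocals and integrating in $n$ with respect to $\mu$, we get
\begin{equation}\label{eq:upper}
\int\frac{d\mu}q\leq\frac14.
\end{equation}

\emph{Step 2: the masses of the two parts.} The convexity of $\Psi$ gives
$$\int_B(a_\pm-\zeta)\cdot\nabla\Psi(\zeta)\,\nu_\pm\,d\zeta=\int_B(a_\pm-\zeta)\cdot\bigl(\nabla\Psi(\zeta)-\nabla\Psi(a_\pm)\bigr)\nu_\pm\,d\zeta\leq0.$$
Hence Lemma \ref{lem:identity} yields $q(a_\pm)\leq(\beta-2)M_\pm+(4-\beta)M_\pm=2M_\pm$. By Jensen's inequality,
\begin{equation}\label{eq:masses}
\int_B\frac{\nu_\pm}q\,d\zeta\geq\frac{M_\pm}{q(a_\pm)}\geq\frac12.
\end{equation}

\emph{Step 3: a lower bound.} Since $q$ is affine and positive on $\Bc$, the function $1/q$ is a positive multiple of the conformal factor $\sigma$ of a M\"obius map $\tau$ of $\Sph^4$ of the form \eqref{eq:tau}. We have $(-\Delta+2)\sigma=2\sigma^3$, so \eqref{eq:mu} gives
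$$\int\sigma\,d\mu=\frac23\int_{\Sph^4}\Phi\,\sigma^3\,dw.$$
Let $M'_\pm=\int_B\sigma\nu_\pm\,d\zeta$ and $M'=\min\{M'_+,M'_-\}$. Let $\pi_\pm$ be the image under $\tau$ of the probability measure $\sigma\nu_\pm\,dw/(3M'_\pm)$ on $\Sph^4$. By \eqref{eq:G} and \eqref{eq:mobius},
$$\cG\nu_\pm(X)=M'_\pm\,\sigma(X)\int\frac{d\pi_\pm(Y)}{1-\tau(X)\cdot Y},$$
and therefore
\begin{equation*}
\Phi(X)\geq M'\sigma(X)\iint\min\left\{\frac1{1-\tau(X)\cdot Y},\frac1{1-\tau(X)\cdot Z}\right\}d\pi_+(Y)\,d\pi_-(Z).
\end{equation*}
The Jacobian of $\tau$ is $\sigma^4$, and the measures $\pi_\pm$ are absolutely continuous. So \eqref{eq:caps} gives $\int\sigma\,d\mu>\frac23\cdot\frac34M'=\frac12M'$. In terms of $q$, and using \eqref{eq:masses}, this says that
\begin{equation*}
\int\frac{d\mu}q>\frac12\min_\pm\int_B\frac{\nu_\pm}q\,d\zeta\geq\frac14.
\end{equation*}
This contradicts \eqref{eq:upper}.
\end{proof}

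\section{Proofs of Theorems \ref{thm:main} and \ref{thm:convex}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
The first assertion follows from Propositions \ref{prop:ext} and \ref{prop:sign}. For the second, consider the linear functional $e\mapsto\int_B\partial_eU\,d\zeta$ on the span of $e_{k+1},\dots,e_{N+1}$. Its kernel has codimension at most one. For $e$ in the kernel, $\partial_eU$ has one sign and integral zero, so it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a reflection we may assume $\gamma\geq0$. We write $z$ for the last coordinate, and call a unit vector horizontal if it is orthogonal to $e_{N+1}$.

We first record a consequence of Proposition \ref{prop:sign}. Whenever it applies to a direction $e$, one of $\nu_\pm$ vanishes, so $\Phi\equiv0$ and $p\equiv0$. Adding the two identities \eqref{eq:identity} gives
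\begin{equation}\label{eq:zero}
\int_B\bigl(\beta-N+(n-\zeta)\cdot\nabla\Psi\bigr)\,g\,|\partial_eU|\,d\zeta=0\qquad\text{for all }n\in\R^{N+1}.
\end{equation}

\emph{Case 1: $N=2$ or $\gamma=0$.} Proposition \ref{prop:sign} applies to $\Psi=\gamma z$ and every horizontal $e$. The first factor in \eqref{eq:zero} is $\beta-N+\gamma(n_{N+1}-z)$. Since $(\beta,\gamma)\neq(N,0)$, we can choose $n$ so that it has no zero on $\Bc$. Hence $\partial_eU\equiv0$, and $u$ depends only on $z$.

\emph{Case 2: $N\geq3$, $\gamma>0$ and $\beta\leq N$.} Take $\Psi=\gamma z$ and $n=-e_{N+1}$. We claim that $\beta+(\xi-n)\cdot\nabla U_j\geq0$ for all $j$. For $j=0$ this follows from \eqref{eq:base}. If it holds for $j$, then
$$D_ng_j\geq\bigl(N-\beta+\gamma(1+z)\bigr)g_j\geq0,$$
and \eqref{eq:Dn} gives it for $j+1$. In the limit $D_ng\geq0$. So for every horizontal $e$, Lemma \ref{lem:identity} yields
$$0\leq p(n)=-\int_B\bigl(N-\beta+\gamma(1+z)\bigr)\nu_\pm\,d\zeta.$$
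This forces $\nu_\pm\equiv0$, and again $u$ depends only on $z$.

\emph{Case 3: $N\geq3$, $\gamma>0$ and $N<\beta\leq2N$.} We use a M\"obius map to replace the linear field by a convex field with its minimum at the origin. Choose $b\in(0,1)$ such that
$$\gamma(1-b^2)=(\beta-N)\,b.$$
Let $\tau$ and $\sigma$ be given by \eqref{eq:tau}, and put $y=1-bz$. The function $\tilde g=\sigma^N\,g\circ\tau$ is a probability density on $\SN$. The last coordinate of $\tau$ is $\frac{1-b^2}{by}-\frac1b$. So \eqref{eq:green} and \eqref{eq:mobius} give, for a constant $\tilde c$,
\begin{equation*}
\log\tilde g(\xi)=\tilde c-\beta\intS\log(1-\xi\cdot\eta)\,\tilde g(\eta)\,dw(\eta)+\tilde\Psi(\xi),\qquad\tilde\Psi=(\beta-N)\Bigl(\log y+\frac1y\Bigr).
\end{equation*}
Thus $\tilde U=\log\tilde g-\tilde\Psi$ solves \eqref{eq:green} for the field $\tilde\Psi$.

The function $\log y+1/y$ has a critical point at $y=1$ and second derivative $(2-y)/y^3$. On $\Bc$ we have $0<y<2$. Hence $\tilde\Psi$ is convex and $\nabla\tilde\Psi(0)=0$, so Proposition \ref{prop:sign} applies to the extension of $\tilde U$ and every horizontal $e$. For $n=e_{N+1}/b$ we compute
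$$\beta-N+(n-\zeta)\cdot\nabla\tilde\Psi=(\beta-N)\Bigl(1-y\Bigl(\frac1y-\frac1{y^2}\Bigr)\Bigr)=\frac{\beta-N}y>0.$$
By \eqref{eq:zero}, $\partial_e\tilde U\equiv0$. Therefore $\tilde g$ is axially symmetric. Since $\tau$ commutes with the rotations about the axis, so are $g$ and $u$.

Finally, for $N=2$ the range $\alpha\geq\frac12$ is exactly $0<\rho\leq16\pi$ in \eqref{eq:onsager}. This proves Lin's conjecture.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:free}]
By the Lagrange multiplier rule, a critical point $g$ of \eqref{eq:free} satisfies
$$\log g(\xi)=c-\beta\intS\log(1-\xi\cdot\eta)\,g(\eta)\,dw(\eta)+\lambda\cdot\xi$$
for some $c\in\R$ and $\lambda\in\R^{N+1}$. Apply Theorem \ref{thm:main} if $\lambda\neq0$, and Theorem \ref{thm:convex} with $\Psi=0$ and $k=0$ if $\lambda=0$. In both cases $g$ is symmetric about some axis. This axis contains the center of mass $a$.
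\end{proof}

\end{document}
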